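\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Lp}{\mathcal{L}}
\newcommand{\ve}{\varepsilon}

\title[Fractional Sobolev extremals]{Uniqueness and sharp stability of fractional Sobolev extremals for $p>2$ in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $s\in(0,1)$ and every $p>2$, we prove that the Sobolev inequality in $W^{s,p}(\R^N)$ has exactly one extremal, up to the natural symmetries, in all sufficiently large dimensions. In these dimensions we also prove a stability inequality with the optimal exponent. The proofs use the action of the fractional $p$-Laplacian on power functions to obtain Hadamard properties that are uniform in $N$.
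\end{abstract}

\keywords{Fractional Sobolev inequality; uniqueness; quantitative stability; fractional $p$-Laplacian.}
\maketitle

\section{Introduction}

The extremals of a Sobolev inequality describe how compactness is lost in problems with critical growth. Their uniqueness is a basic ingredient of blow-up analysis and of quantitative forms of the inequality.

Let $0<s<1$, $p>1$, $N>sp$ and $q=\frac{Np}{N-sp}$. We study the inequality
\begin{equation}\label{sob}
[f]^p\coloneqq\int_{\R^{2N}}\frac{|f(x)-f(y)|^p}{|x-y|^{N+sp}}\,dx\,dy\ \ge\ \mathcal S\,\|f\|_q^p
\end{equation}
in $D^{s,p}=\{f\in L^q(\R^N)\colon [f]<\infty\}$, where $\mathcal S$ is the best constant. An \emph{extremal} is a non-zero function for which equality holds. Up to a factor, it is a positive solution of $(-\Delta_p)^sU=U^{q-1}$, where
\[
(-\Delta_p)^sf(x)=2\,\mathrm{p.v.}\!\int_{\R^N}\frac{\Psi_p(f(x)-f(y))}{|x-y|^{N+sp}}\,dy,\qquad \Psi_p(a)=|a|^{p-2}a .
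\]

The extremals were found by Aubin and Talenti \cite{Au,Ta} in the local case, and by Lieb \cite{Li} for $p=2$. For $p\ne2$, Brasco, Mosconi and Squassina \cite{BMS} proved that they are radial and monotone, and determined their decay. They also conjectured that all extremals are obtained from a single, explicit function by translations, dilations and constant factors. See \cite{MM} for the weighted problem, and \cite{XY} for a recent moving plane method for weak solutions. The uniqueness question is difficult because the radial equation is not an ODE, and because conformal invariance \cite{Li} and the extension method \cite{FLS} are tied to $p=2$.

\subsection{Main results}
We write radial functions as $U(x)=u(t)$, where $t=\log|B_{|x|}|$. An extremal is called \emph{normalized} if it is positive, radial about the origin, and
\[
\int_{\{t<0\}}U^q\,dx=\int_{\{t>0\}}U^q\,dx=\frac12 .
\]
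We begin with the shape of the extremals.

\begin{theorem}\label{T1}
Let $0<s<1$ and $p>2$. There are numbers $\ve=\ve_N$, comparable to $N^{-1/2}$ and defined by \eqref{eps}, such that as $N\to\infty$
\[
\ve^{-1}e^{y/\ve}\,u(y/\ve)^q\longrightarrow(2\pi)^{-1/2}e^{-y^2/2},
\]
uniformly in $y\in\R$ and in the normalized extremal $u$. If $\mathcal H$ is the best constant in the Hardy inequality $[f]^p\ge\mathcal H\int|f|^p|x|^{-sp}dx$, then
\[
\mathcal S=\mathcal H\,\big(e\sqrt{2\pi}\,|B_1|/\ve\big)^{sp/N}\big(1+o(1/N)\big).
\]
\end{theorem}

Our main result answers the uniqueness question in all but finitely many dimensions, for each pair $(s,p)$ with $p>2$.

\begin{theorem}[Uniqueness]\label{T2}
Let $0<s<1$ and $p>2$. There is $N_0=N_0(s,p)$ such that for $N\ge N_0$ there is exactly one normalized extremal $U$. Equality holds in \eqref{sob} precisely on
\[
\mathcal M=\{a\,U(\lambda(\cdot-x_0))\colon a\in\R,\ \lambda>0,\ x_0\in\R^N\}.
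\]
\end{theorem}

The same estimates give a remainder term.

\begin{theorem}[Sharp stability]\label{T3}
Let $0<s<1$ and $p>2$. If $N_0(s,p)$ is large enough and $N\ge N_0$, there is $c=c(N,s,p)>0$ such that
\begin{equation}\label{stab}
[f]^p-\mathcal S\|f\|_q^p\ge c\inf_{V\in\mathcal M}[f-V]^p\qquad\text{for all }f\in D^{s,p}.
\end{equation}
On the set $\{[f]=1\}$, the exponent $p$ on the right cannot be lowered.
\end{theorem}

Inequalities of this kind are due to Bianchi and Egnell \cite{BE} for $s=1$, $p=2$, to Chen, Frank and Weth \cite{CFW} for $p=2$, and to Figalli and Zhang \cite{FZ} for $s=1$. To our knowledge, neither Theorem \ref{T2} nor Theorem \ref{T3} was known for any $(N,s,p)$ with $0<s<1$ and $p>2$.

Our starting point is the work of Del Pezzo and Quaas \cite{DQ}. They compute $(-\Delta_p)^s|x|^\beta$ by reducing it to a one-dimensional hypergeometric integral and pairing the radii $\rho$ and $1/\rho$; see also \cite{FS} and \cite[Appendix A]{BMS}. They then modify these powers into barriers and deduce Hadamard properties. We carry out this program uniformly in $N$, near the exponent at which their constant equals the Hardy constant. The barriers control an extremal in the regions where Theorem \ref{T1} gives no information. This leads to a spectral gap, with no differentiability of the extremal required.

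\begin{remark}
Several other ideas are borrowed. The appearance of the Gaussian logarithmic Sobolev inequality as $N\to\infty$ is known for $p=2$; see \cite{Be,DEFFL}. The identities \eqref{hardy} and \eqref{picone} are ground state representations in the sense of Frank and Seiringer \cite{FS}. Section \ref{suniq} quantifies the convexity of $[f]^p$ in $f^p$, for which see \cite{BF}. Section \ref{sstab} follows the local-to-global scheme of \cite{BE}, and its last step adapts an example from \cite{FZ}.
\end{remark}

We do not solve the problem in every dimension. The threshold $N_0$ comes from a compactness argument and is not explicit. We also make no claim about the explicit formula proposed in \cite{BMS}.

\medskip
\noindent{\bf Open problem:} {\it Let $p>2$. Decide whether the extremal is unique, up to symmetries, when $sp<N<N_0(s,p)$.}

\subsection*{Plan of the paper}
Section \ref{sprel} collects known facts. Section \ref{sprof} contains the radial computations and the proof of Theorem \ref{T1}. The Hadamard properties are established in Section \ref{shad} and the spectral gap in Section \ref{sgap}. Theorems \ref{T2} and \ref{T3} follow in Sections \ref{suniq} and \ref{sstab}.

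\section{Preliminaries}\label{sprel}

We fix $0<s<1$ and $p>2$, and put
\[
\theta=sp,\qquad \tau=\theta/N,\qquad \kappa=q/p=1/(1-\tau).
\]
The dimension is always large. Unless otherwise indicated, the positive constants $c,C$, and those implicit in $\asymp$, depend only on $s$ and $p$. Lower bounds on $N$, and the terms $o(1)$ as $N\to\infty$, may depend on parameters fixed earlier. They never depend on the extremal or on the function $\psi$ of Section \ref{sgap}.

We use the density of $C_c^\infty(\R^N)$ in $D^{s,p}$ and the following results.
\begin{enumerate}
\item[(F1)] Extremals exist. Each is bounded, of constant sign, and radially monotone about some point, and $|x|^{(N-sp)/(p-1)}U(x)$ has a finite non-zero limit at infinity \cite[Theorem 1.1]{BMS}, \cite[Theorem 1.1]{MM}. Extremals are continuous, by the interior estimates of \cite{IMS}.
\item[(F2)] If $\|f_n\|_q=1$ and $[f_n]^p\to\mathcal S$, then after translations and norm-preserving dilations a subsequence converges in $D^{s,p}$ to an extremal \cite[Section 3]{MM}.
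\item[(F3)] If $0\le g\in H^1(\R)$ and $\int g^2=1$, then
\[
2\int g'^2-\int g^2\log g^2\ge e_0\coloneqq1+\tfrac12\log 2\pi,
\]
with equality exactly when $g^2$ is a translate of the standard Gaussian density \cite{Gr,Ca}.
\end{enumerate}
By (F1), every extremal can be normalized using the symmetries of \eqref{sob}.

The weighted arithmetic--geometric mean inequality for $a$ and $\sqrt{ab}$ gives
\begin{equation}\label{young}
\tfrac{p-1}p\,a+\tfrac1p\,b-a^{1-1/p}b^{1/p}\ge\tfrac1p(\sqrt a-\sqrt b)^2,\qquad a,b\ge0 .
\end{equation}
For $0<r\le1$ and $A,B\in\R$, let
\[
P_r(A,B)=|A-rB|^p-(1-r)^{p-1}\big(|A|^p-r|B|^p\big).
\]

\begin{lemma}\label{LP}
Let $0<r<1$.
\begin{enumerate}
\item[(a)] $P_r(A,B)=\frac{p(p-1)}2r(1-r)^{p-2}|y_0|^{p-2}(A-B)^2$ for some $y_0$ between $B$ and $Z=A+\frac r{1-r}(A-B)$.
\item[(b)] If $A,B\ge0$, then $P_r(A,B)\ge r(1-r)^{p-1}(A^{p/2}-B^{p/2})^2$.
\item[(c)] $P_r(A,B)$ does not increase when $A$ and $B$ are projected onto the same closed interval.
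\end{enumerate}
\end{lemma}

\begin{proof}
Since $A=(1-r)Z+rB$,
\[
\frac{P_r(A,B)}{(1-r)^{p-1}}=(1-r)|Z|^p+r|B|^p-|A|^p=p(p-1)\int_\R|y|^{p-2}T(y)\,dy .
\]
For $B\le A$ we have $T(y)=\big(\min\{r(y-B),\,A-rB-(1-r)y\}\big)_+$, and the other case is symmetric. The function $T$ is supported between $B$ and $Z$ and has integral $r(A-B)^2/(2(1-r))$, which gives (a). It decreases when $A$ and $B$ move towards each other, which gives (c). Integrating only between $B$ and $A$ gives $r(B^p+(p-1)A^p-pA^{p-1}B)$, so (b) follows from \eqref{young}.
\end{proof}

\section{Power functions and the Gaussian profile}\label{sprof}

\subsection{The radial kernel}
We use the coordinates $t=\log|B_{|x|}|$ and $\omega=x/|x|$. Then $dx=e^tdt\,d\omega$, where $d\omega$ is the uniform probability measure on the sphere. As in \cite{DQ}, we rely on the formula \cite[3.665]{GR}
\begin{equation}\label{hyp}
\int_0^\pi\frac{\sin^{n-2}\vartheta\,d\vartheta}{(1-2\rho\cos\vartheta+\rho^2)^{a}}
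=B\big(\tfrac{n-1}2,\tfrac12\big)\,F\big(a,a-\tfrac n2+1;\tfrac n2;\rho^2\big),\quad 0\le\rho<1,
\end{equation}
where $B$ and $F$ are the beta and hypergeometric functions. For $z>0$ set
\[
k(z)=N^{-1-\theta/2}e^{-\tau z}F\big(\tfrac{N+\theta}2,1+\tfrac\theta2;\tfrac N2;e^{-2z/N}\big).
\]
Let $\pi_z$ be the probability measure proportional to $|e^{-z/N}\omega-\omega'|^{-N-\theta}d\omega\,d\omega'$. By \eqref{hyp}, $[f]^p=2|B_1|^{1+\tau}N^{1+\theta/2}\,\E(f)$, where
\[
\E(f)=\int_0^\infty\!\!\int_\R\int|f(t,\omega)-f(t+z,\omega')|^p\,d\pi_z\;e^{(1-\tau)t}\,dt\;k(z)\,dz .
\]
We write $\langle f,\zeta\rangle=\frac1p\E'(f)\zeta$ and $S=\min\E(f)/\|f\|_q^p$. The averaging operator defined by $\pi_z$ acts on spherical harmonics of degree $j$ as multiplication by a number $\lambda_j(z)$.

\begin{lemma}\label{Lk}
The function $k$ is decreasing, $k(z)\asymp z^{-1-\theta}$ for $z\le1$, and
\[
k(z)\asymp e^{-\tau z}\min\{z,N\}^{-1-\theta/2}\quad\text{for }z\ge1.
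\]
In particular, for $z\ge1$,
\begin{equation}\label{ktail}
k(z)\le Cz^{-1-\theta/2},\quad k(z)\le Ck(z+1),\quad\int_z^\infty k\le C\min\{z,N\}k(z).
\end{equation}
Moreover, $1=\lambda_0\ge\lambda_1\ge\dots>0$, $\ 1-\lambda_1\ge\frac{N-1}{2N}(1-\lambda_2)$, and
\begin{equation}\label{lam2}
(1-\lambda_2(z))k(z)=\kappa\tau\int_z^\infty\big(1-e^{-(1-\tau)(y-z)}\big)k(y)\,dy .
\end{equation}
\end{lemma}

\begin{proof}
Put $\xi_i=2i/N$. The hypergeometric series reads
\[
k(z)=\frac1N\sum_{i\ge0}a_ie^{-(\tau+\xi_i)z},\qquad
a_i=N^{-\theta/2}\frac{(\frac{N+\theta}2)_i(1+\frac\theta2)_i}{(\frac N2)_i\,i!}.
\]
Since $\Gamma(x+\theta/2)/\Gamma(x)\asymp x^{\theta/2}$ for $x\ge1$, we have $a_i\asymp\big((\xi_i+\frac1N)(1+\xi_i)\big)^{\theta/2}$. The bounds on $k$ follow by comparison with an integral if $z\le N$, and with the term $i=0$ if $z\ge N$.

The density of $\pi_z$ is a positive mixture of the kernels $e^{h\omega\cdot\omega'}$, $h>0$. Their multipliers are proportional to the Bessel functions $I_{j+N/2-1}(h)$, which are positive and decrease in $j$. With $\cos\vartheta=\omega\cdot\omega'$,
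\[
1-\lambda_1=\int(1-\cos\vartheta)\,d\pi_z\ge\frac12\int\sin^2\vartheta\,d\pi_z,\qquad
1-\lambda_2=\frac N{N-1}\int\sin^2\vartheta\,d\pi_z .
\]
Finally, \eqref{hyp} with $n=N+2$ gives
\begin{equation}\label{lamser}
(1-\lambda_2(z))k(z)=\frac\tau N\sum_{i\ge0}\frac{a_ie^{-(\tau+\xi_i)z}}{(\tau+\xi_i)(1+\xi_i)},
\end{equation}
which is \eqref{lam2} term by term.
\end{proof}

From now on $r=r(z)=e^{-z/q}$. Define $H$, the measure $\nu$, and $\ve>0$ by
\begin{equation}\label{eps}
H=\int_0^\infty(1-r)^pk\,dz,\quad d\nu=\tfrac{p-1}p\,r(1-r)^{p-2}k\,dz,\quad \ve^2\int_0^\infty z^2\,d\nu=\tau H .
\end{equation}
Then $H\asymp1$ and $\ve^2\asymp1/N$. By \cite[Theorem 1.1]{FS}, $\mathcal H=2|B_1|N^{1+\theta/2}H$. Integrating \eqref{lamser} term by term, and using
\[
\frac{B(x+1,p-1)}{B(x,p+1)}=\frac{x(x+p)}{p(p-1)}\quad\text{with }x=q(\tau+\xi_i),
\]
we find $\int(1-\lambda_2)\,d\nu=\kappa^2\tau H$. By Lemma \ref{Lk}, the densities of $z^2d\nu$ and $\tau^{-1}(1-\lambda_2)d\nu$ have integrable majorants independent of $N$. So, for every $\eta>0$ and all $R$ large enough,
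\begin{equation}\label{tight}
\ve^2\int_{1/R}^Rz^2\,d\nu\ge(1-\eta)\tau H,\qquad\int_{1/R}^R(1-\lambda_2)\,d\nu\ge(1-\eta)\tau H .
\end{equation}

On radial functions, $|x|^\theta(-\Delta_p)^s$ is a constant multiple of
\[
\Lp\phi(t)=\int_0^\infty\Big[\Psi_p\big(\phi(t)-\phi(t+z)\big)+e^{-(1-\tau)z}\Psi_p\big(\phi(t)-\phi(t-z)\big)\Big]k(z)\,dz .
\]
If $\phi$ is $C^2$ near $t$, the bracket is $O(z^p)$ as $z\to0$. In these variables the formula of \cite[Theorem 1.1]{DQ} becomes, for $0<\beta<\frac{1-\tau}{p-1}$,
\[
\Lp e^{-\beta t}=\mathcal C(\beta)e^{-(p-1)\beta t},\qquad
\mathcal C(\beta)=\int_0^\infty(1-e^{-\beta z})^{p-1}\big(1-e^{-(1-\tau-(p-1)\beta)z}\big)k\,dz .
\]
We have $\mathcal C(1/q)=H$ and $\mathcal C'(1/q)=0$. Lemma \ref{Lk} bounds $\mathcal C''$ uniformly near $1/q$, so
\begin{equation}\label{Cbeta}
\mathcal C(\beta)\ge H-C(\beta-1/q)^2\qquad\text{if }|\beta-1/q|\le\tfrac1{2pq}.
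\end{equation}

For a radial function $u\ge0$, put $v=e^{t/q}u$. If $v\in L^p(\R)$, integrating the definition of $P_r$ in $t$ gives
\begin{equation}\label{hardy}
\E(u)=H\int_\R v^p\,dt+\int_0^\infty\!\!\int_\R P_r\big(v(t),v(t+z)\big)\,dt\;k\,dz .
\end{equation}

\subsection{The Gaussian profile}
For a normalized extremal $u$ we use the notation
\[
v=e^{t/q}u,\qquad m=v^q,\qquad W=Sm^\tau=Su^{q-p}e^{\tau t}.
\]
Thus $m$ is a probability density on $\R$ with median $0$. It decays exponentially by (F1), and $m\le1$ because $u$ is non-increasing. For radial $\zeta\in D^{s,p}$, the Euler--Lagrange equation reads
\begin{equation}\label{EL}
\langle u,\zeta\rangle=S\int_\R u^{q-1}\zeta\,e^t\,dt=\int_\R Wu^{p-1}\zeta\,e^{(1-\tau)t}\,dt .
\end{equation}

\begin{proof}[Proof of Theorem \ref{T1}]
Write $v(t)^p=\ve^{1-\tau}g(\ve t)^2$ in \eqref{hardy}. Then $\int v^q=\int g^{2\kappa}$ and
\begin{equation}\label{resc}
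\frac{\ve^\tau\E(u)}H=\int g^2+\tau\mathcal D(g),
\end{equation}
where
\[
\mathcal D(g)=\frac1{\tau H}\int_0^\infty\!\!\int_\R P_r\big(g(y)^{2/p},g(y+\ve z)^{2/p}\big)\,dy\;k\,dz .
\]

\noindent{\bf Step 1}. \emph{An upper bound for $S$.}
Let $g=\chi^{p/2}$, with $0\le\chi\in C_c^\infty(\R)$ and $\int g^2=1$. Since $zr/(1-r)\le q$, Lemma \ref{LP}(a) shows that the inner integral in $\mathcal D(g)$ equals
\[
\tfrac{2(p-1)}p\,r(1-r)^{p-2}\ve^2z^2E(z),
\]
where $E$ is uniformly bounded and tends to $\int g'^2$ uniformly for bounded $z$. By \eqref{tight}, $\mathcal D(g)\to2\int g'^2$. Also $(\int g^{2\kappa})^{1/\kappa}=1+\tau\int g^2\log g^2+o(\tau)$. Letting $g^2$ approach the Gaussian density, we obtain
\begin{equation}\label{Sup}
\ve^\tau S/H\le1+e_0\tau+o(\tau).
\end{equation}

\noindent{\bf Step 2}. \emph{A moment bound.}
From here on $u$ is a normalized extremal. For $\lambda>0$ and $a,b\ge0$, H\"older's inequality gives
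\[
|a^{1+\lambda}-b^{1+\lambda}|^p\le\frac{(1+\lambda)^p}{1+p\lambda}\Psi_p(a-b)(a^{1+p\lambda}-b^{1+p\lambda}).
\]
Apply \eqref{sob} to $u^{1+\lambda}$ and test \eqref{EL} with $u^{1+p\lambda}$. With $\sigma=-q\log u$ and $\Lambda(\lambda)=\log\int e^{-\lambda\sigma}m\,dt$, the result is
\[
(1-\tau)\Lambda(\lambda)\le\Lambda((1-\tau)\lambda)+p\log(1+\lambda)-\log(1+p\lambda).
\]
The two sides agree to first order at $\lambda=0$. Hence $\tau(1-\tau)\operatorname{Var}_m(\sigma)\le p(p-1)$.

A dilation translates $m$ and adds a constant to $\sigma$, so suppose for a moment that $\int\sigma m=0$. We have $m=e^{t-\sigma}\le1$. At each point, therefore, either $|t|\le2|\sigma|$, or $t<0$ and $m\le e^{t/2}$. This gives $\operatorname{Var}_m(t)\le4\operatorname{Var}_m(\sigma)+16\le CN$. Returning to median zero, the probability density $\rho=g^{2\kappa}$ satisfies
\begin{equation}\label{mom}
\int y^2\rho(y)\,dy\le C .
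\end{equation}

\noindent{\bf Step 3}. \emph{Compactness.}
Since $g^2=\rho^{1-\tau}\ge\rho-\tau\rho\log\rho$, \eqref{resc} and \eqref{Sup} give $\int g^2\le C$ and
\begin{equation}\label{free}
\mathcal D(g)-\int\rho\log\rho\le\tau^{-1}\big(\ve^\tau S/H-1\big)\le e_0+o(1).
\end{equation}
Use Lemma \ref{LP}(b) for $1\le z\le3$, and write $h=(z+h)-z$. This yields
\[
\|g(\cdot+\ve h)-g\|_2^2\le C\ve^2\mathcal D(g),\qquad 0<h\le1.
\]
So the averages $g_h(y)=h^{-1}\int_0^hg(y+\ve z)\,dz$ satisfy
\[
\|g_h'\|_2^2\le Ch^{-2}\mathcal D(g),\qquad\|g_h-g\|_2^2\le C\ve^2\mathcal D(g).
\]
The monotonicity of $u$ gives
\begin{equation}\label{sand}
e^{-h}g_h(y)\le g(y)\le e^hg_h(y-\ve h).
\end{equation}
In particular $\|g\|_\infty^2\le C\|g_1\|_2\|g_1'\|_2\le C\mathcal D(g)^{1/2}$. Inserting this in \eqref{free}, we get $\mathcal D(g)\le C$.

For each fixed $h$, the functions $g_h$ are now bounded in $H^1(\R)$. By \eqref{mom} they are uniformly small at infinity. Along a subsequence of any sequence of extremals with $N\to\infty$, they converge uniformly to a function $g_\infty\in H^1(\R)$ that does not depend on $h$. By \eqref{sand}, $g\to g_\infty$ uniformly. By \eqref{mom} and the bound $\rho|\log\rho|\le C\rho^{3/4}$, the function $g_\infty^2$ is a probability density with median zero, and $\int\rho\log\rho\to\int g_\infty^2\log g_\infty^2$.

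\smallskip
\noindent{\bf Step 4}. \emph{The limit.}
Let $K\subset\{g_\infty>0\}$ be compact. For $y\in K$ and $z\in[1/R,R]$, Lemma \ref{LP}(a) shows that the integrand $P_r$ in $\mathcal D(g)$ equals
\[
(1+o(1))\tfrac{2(p-1)}p\,r(1-r)^{p-2}\big(g(y+\ve z)-g(y)\big)^2 .
\]
The quotients $(g(\cdot+\ve z)-g)/(\ve z)$ tend to $g_\infty'$ in distributions, uniformly in these $z$. Lower semicontinuity and \eqref{tight} give $\liminf\mathcal D(g)\ge2\int g_\infty'^2$.

By \eqref{free} and (F3), $g_\infty^2$ is the standard Gaussian density and equality holds in \eqref{Sup}. Since $\mathcal S/\mathcal H=|B_1|^\tau S/H$, both assertions follow.
\end{proof}

We record that $S/H\to1$ and that, for each fixed $R$,
\begin{equation}\label{core}
\frac{W(t)}H\to1,\qquad\frac{v(t+z)}{v(t)}\to1\qquad\text{uniformly for }|t|\le R/\ve,\ |z|\le R .
\end{equation}

\section{Hadamard properties}\label{shad}

In this section and the next, $u$ is a normalized extremal.

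\subsection{Pointwise inequalities}
The first lemma is a radial form of the relation between weak and viscosity solutions \cite{KKL}.

\begin{lemma}\label{Ltouch}
Let $\phi\in C^2(\R)$ satisfy $\phi(t_*)=u(t_*)$. Let $\tilde\phi$ equal $\phi$ on $J=[t_*-1,t_*+1]$ and $u$ elsewhere. If $\phi\le u$ in $J$, then $\Lp\tilde\phi(t_*)\ge W(t_*)u(t_*)^{p-1}$. If $\phi\ge u$ in $J$, the opposite inequality holds.
\end{lemma}

\begin{proof}
Suppose the first assertion fails. Let $\hat\phi$ equal $\phi-a(t-t_*)^2+b$ on $J$ and $u$ elsewhere, with $0<b\ll a\ll1$. Then $\zeta=(\hat\phi-u)_+$ is non-zero and is supported in $|t-t_*|\le\sqrt{b/a}$. There $\Lp\hat\phi<Wu^{p-1}$, by continuity. Since $\Psi_p$ is increasing,
\[
\langle u,\zeta\rangle\le\langle\hat\phi,\zeta\rangle=\int\Lp\hat\phi\;\zeta\,e^{(1-\tau)t}dt<\int Wu^{p-1}\zeta\,e^{(1-\tau)t}dt .
\]
This contradicts \eqref{EL}. The second assertion is symmetric.
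\end{proof}

\begin{lemma}\label{Lharn}
For every $t\in\R$,
\begin{gather}
u(t-1)\le Cu(t),\qquad\int_0^\infty u(t-z)^{p-1}e^{-(1-\tau)z}k(z+1)\,dz\le Cu(t)^{p-1},\label{H1}\\
W(t)\le C\int_4^\infty\Big(1-\frac{u(t+z)}{u(t)}\Big)^{p-1}k(z)\,dz.\label{H2}
\end{gather}
Consequently, for each $\delta>0$ there are $L_\delta,c_\delta>0$ such that
\begin{equation}\label{steep}
W(t)\ge\delta\quad\Longrightarrow\quad u(t+L_\delta)\le(1-c_\delta)u(t).
\end{equation}
\end{lemma}

\begin{proof}
Let $a=u(t)-u(t+4)$. On $[t,t+4]$, the function $u+a(\cdot-t-2)^2$ is at most $u(t)$ at the midpoint, and at least $u(t)$ outside $(t+1,t+3)$. So it has a minimum point $t_*\in[t+1,t+3]$.

Apply Lemma \ref{Ltouch} to the parabola touching $u$ from below at $t_*$. The range $z<1$ contributes at most $Ca^{p-1}$. Using the monotonicity of $u$ and \eqref{ktail}, we obtain
\begin{multline*}
W(t_*)u(t_*)^{p-1}+c\int_0^\infty\big(u(t-z)-u(t)\big)^{p-1}e^{-(1-\tau)z}k(z+3)\,dz\\
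\le C\int_4^\infty\big(u(t)-u(t+z)\big)^{p-1}k(z)\,dz\le Cu(t)^{p-1}.
\end{multline*}
Here $a^{p-1}$ was absorbed in the range $4\le z\le5$. Dropping the first term gives \eqref{H1}. Then $W(t_*)u(t_*)^{p-1}\ge cW(t)u(t)^{p-1}$, which gives \eqref{H2}. Finally, \eqref{H2} implies $W(t)\le C(1-u(t+L)/u(t))^{p-1}+CL^{-\theta/2}$ for $L\ge4$, and \eqref{steep} follows.
\end{proof}

In particular, $m(t)\asymp m(t+h)$ for $|h|\le1$.

\subsection{Hadamard-type estimates}
We compare $u$ with a power whose exponent varies slowly. The variation pays for the values of $u$ outside the region of comparison.

\begin{lemma}\label{Lhad}
There are $b_0,C_0>0$, depending only on $s$ and $p$, with the following property. Let $0\le b\le b_0$, and let $I$ be a closed half-line with endpoint $t_0$. If $W\le H-C_0b^2$ in $I$, then
\[
v(t)\le C_0\,v(t_0)\,e^{-b|t-t_0|}\qquad\text{in }I .
\]
\end{lemma}

\begin{proof}
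The facts used below are invariant under translation of $t$, so let $t_0=0$. Put $\gamma=\frac1{2q}$ and take $a>0$ with $a+b_0\le\frac1{2pq}$. Let $\phi(t)=\exp(-\int_0^t\beta)$, where
\[
\beta(t)=\begin{cases}
\frac1q+b-a(1+e^{\gamma t})^{-1}&\text{if }I=[0,\infty),\\[2pt]
\frac1q-b+a(1+e^{-\gamma t})^{-1}&\text{if }I=(-\infty,0].
\end{cases}
\]
Then $\beta\ge\gamma$, $\ (p-1)\beta+\gamma\le1-\tau$, and $\beta'(t)\ge ca\,e^{-\gamma|t|}$. So $\phi$ lies below its tangent power: $\phi(t+z)\le\phi(t)e^{-\beta(t)z}$ for all $z\in\R$. For $1\le z\le2$ the difference is at least $ca\,e^{-\gamma|t|}\phi(t)$. By \eqref{Cbeta}, for $t\in I$,
\[
\frac{\Lp\phi}{\phi^{p-1}}\ge\mathcal C(\beta(t))+ca\,e^{-\gamma|t|}\ge H-Cb^2+(ca-Ca^2)e^{-\gamma|t|}.
\]
Fix $a$ small and take $C_0\ge C$. Then
\begin{equation}\label{barrier}
\Lp\phi\ge\big(W+c\,e^{-\gamma|t|}\big)\phi^{p-1}\qquad\text{in }I .
\end{equation}

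By (F1), $u/\phi\to0$ at the infinite end of $I$. Hence $A=\max_Iu/\phi$ is attained at some $t_*$. Since $e^{t/q}\phi\le Ce^{-b|t|}$ in $I$, it suffices to prove $A\le Cu(0)$. If $|t_*|\le1$, this follows from \eqref{H1}. Otherwise we apply Lemma \ref{Ltouch} to $A\phi$, which lies above $u$ on all of $I$. It remains to estimate the contribution of the points $t'\notin I$.

\smallskip
\noindent{\it Case 1:} $I=[0,\infty)$. For $t'<0$,
\[
\Psi_p\big(u(t_*)-u(t')\big)\ge\Psi_p\big(A\phi(t_*)-A\phi(t')\big)-u(t')^{p-1}.
\]
So \eqref{barrier} and \eqref{H1} give $e^{-\gamma t_*}(A\phi(t_*))^{p-1}\le Cu(0)^{p-1}e^{-(1-\tau)t_*}$. Since $(p-1)\beta+\gamma\le1-\tau$, we get $A\le Cu(0)$.

\smallskip
\noindent{\it Case 2:} $I=(-\infty,0]$. For $t'>0$,
\[
\Psi_p\big(u(t_*)-u(t')\big)\ge\Psi_p\big(A\phi(t_*)-A\phi(t')\big)-(p-1)u(t_*)^{p-2}u(0).
\]
So \eqref{barrier} gives $e^{-\gamma|t_*|}A\phi(t_*)\le Cu(0)$. Since $\beta\ge\gamma$, again $A\le Cu(0)$.
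\end{proof}

\begin{lemma}\label{Ldecay}
For each $M\ge1$ there is $R_M$ such that, for large $N$,
\begin{equation}\label{decay}
v(t')\le C_0\,v(t)\,e^{-M\ve|t'-t|}\quad\text{if }t'\ge t\ge R_M/\ve\ \text{ or }\ t'\le t\le-R_M/\ve .
\end{equation}
Moreover,
\begin{equation}\label{grad}
u(t)-u(t+1)\le C\,W(t)^{1/(p-1)}u(t)\qquad\text{if }t\le-R_1/\ve-1 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{Sup}, $W\le H(1+C\tau)(m/\ve)^\tau$. Given $K$, Theorem \ref{T1} shows that $m/\ve\le e^{-K}$ for $|t|\ge R/\ve$, when $R$ and $N$ are large. If $K$ is large in terms of $M$, then $W\le H-C_0M^2\ve^2$ there. Lemma \ref{Lhad} gives \eqref{decay}.

Test \eqref{EL} with the continuous function that is $1$ on $(-\infty,t]$, is $0$ on $[t+1,\infty)$, and is affine in between. The integrand on the left is non-negative. Keeping only the pairs in $[t-1,t]\times[t+1,t+2]$, and using \eqref{decay}, we get
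\begin{align*}
c\big(u(t)-u(t+1)\big)^{p-1}e^{(1-\tau)t}&\le S\int_{-\infty}^{t+1}v(t')^{q-1}e^{t'/q}\,dt'\\
&\le CSv(t)^{q-1}e^{t/q}=CW(t)u(t)^{p-1}e^{(1-\tau)t}.\qedhere
\end{align*}
\end{proof}

\section{A spectral gap}\label{sgap}

Let $d\mu=U^qdx=m\,dt\,d\omega$, and let $\|\cdot\|$ be the norm of $L^2(\mu)$. For a bounded measurable function $\psi$ on $\R^N$, let $|\psi(t)|$ be the $L^2(d\omega)$ norm of $\psi(t,\cdot)$. Define
\begin{align*}
\Delta_\psi(t,z)&=\int\big(\psi(t,\omega)-\psi(t+z,\omega')\big)^2d\pi_z,\\
K(t,z)&=\big(u(t)-u(t+z)\big)^{p-1}u(t+z)\,e^{(1-\tau)t}k(z),\\
Q(\psi)&=\int_0^\infty\!\!\int_\R K\Delta_\psi\,dt\,dz,\qquad
Q_R(\psi)=\int_{1/R}^R\int_{|t|\le R/\ve}m\,\Delta_\psi\,dt\,d\nu(z),
\end{align*}
and put $X=NQ(\psi)+\|\psi\|^2$. If $\psi_j$ is the component of $\psi$ of spherical degree $j$, then
\begin{equation}\label{harm}
\Delta_\psi=\sum_{j\ge0}\Big[\lambda_j|\psi_j(t+z)-\psi_j(t)|^2+(1-\lambda_j)\big(|\psi_j(t)|^2+|\psi_j(t+z)|^2\big)\Big].
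\end{equation}
In particular $\Delta_\psi\ge\frac12|\psi(t+z)-\psi(t)|^2$.

\subsection{The tails}
\begin{lemma}\label{Ltail}
Let $0<\eta<1$. If $R$ is large in terms of $\eta$, and $N$ is large, then
\begin{gather}
\int_{|t|>R/\ve}m|\psi|^2\,dt\le C\eta X,\label{tail}\\
\int_{|t|\le R/\ve}m|\psi(t+h)-\psi(t)|^2\,dt\le C_{\eta,R}\,Q(\psi)\qquad\text{for }0\le h\le R.\label{shift}
\end{gather}
\end{lemma}

\noindent{\it Ideas of the proof.}
Where $W$ is not small, and near infinity, $u$ drops at a definite rate. There $K$ is non-degenerate, and \eqref{decay} yields a Hardy inequality. Near the origin $u$ is almost flat. There we use long outward jumps, whose total weight is bounded below by \eqref{H2}.

\begin{proof}
Choose $L\ge4$ with $\int_L^\infty z^{p+\theta}e^{-z/2}dz\le\eta$. Let $\delta>0$ be small, depending on $L$, and let $t_1$ be the first point at which $W=\delta$. By \eqref{core}, $\ve t_1\to-\infty$.

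By \eqref{decay} and \eqref{core}, $W\ge\delta/2$ on $[t_1,R_1/\ve]$. For $t\ge R_1/\ve$, \eqref{decay} gives $u(t+z)\le C_0e^{-z/q}u(t)$. In view of \eqref{steep}, there are $L',c'>0$, depending on $\delta$, such that
\begin{equation}\label{drop}
u(t+L')\le(1-c')u(t)\qquad\text{for all }t\ge t_1 .
\end{equation}

\noindent{\bf Step 1}. \emph{The region $t\ge t_1$.}
By \eqref{drop}, \eqref{H1} and $v^p\ge m$, we have $K(t,z)\ge c_\delta m(t)$ for $t\ge t_1$ and $L'\le z\le L'+2$. Compare both $\psi(t)$ and $\psi(t+h)$ with $\psi(t')$, and average over $t'\in[t+L'+1,t+L'+2]$. This gives
\begin{equation}\label{shift1}
\int_{t_1}^\infty m|\psi(t+h)-\psi(t)|^2\,dt\le C_\delta\,Q(\psi),\qquad0\le h\le1 .
\end{equation}
Iterating \eqref{shift1} proves \eqref{shift}.

We next use a discrete Hardy inequality. If $\sum_{i\ge j}a_i\le Ba_j$ for all $j\ge1$, with $a_j\ge0$, and if $x_0=0$, then
\[
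\sum_{j\ge1}a_j|x_j|^2\le4B^2\sum_{j\ge1}a_j|x_j-x_{j-1}|^2 .
\]
Indeed, for finite sums and $Y_j=\sum_{i\le j}|x_i-x_{i-1}|$, summation by parts gives $\sum a_jY_j^2\le2B\sum a_jY_j|x_j-x_{j-1}|$.

Take $0\le\chi(t)\le1$ with $|\chi'|\le\ve$, equal to $0$ for $|t|\le(R_M+1)/\ve$ and to $1$ for $|t|\ge(R_M+2)/\ve$. Apply the inequality to $\chi\psi$, with weights $m$, along progressions of step one in $[t_1,\infty)$ that start next to $\pm R_M/\ve$ and move away from $0$. By \eqref{decay} we may take $B=C/(M\ve)$. Integrating over the starting point and using \eqref{shift1}, we obtain
\[
\int_{t_1}^\infty m\chi^2|\psi|^2\,dt\le\frac{C_\delta}{M^2\ve^2}\big(Q(\psi)+\ve^2\|\psi\|^2\big)\le\eta X,
\]
once $M$ is large in terms of $\delta$ and $\eta$. We require $R\ge R_M+2$.

\smallskip
\noindent{\bf Step 2}. \emph{The shape of $u$ for $t<t_1$.}
Let $d'<d$ be the least numbers with $u(t+d')=\frac34u(t)$ and $u(t+d)=\frac12u(t)$. By \eqref{drop}, $t+d\le t_1+C_\delta$. Since $e^{-\tau t}W$ is non-increasing, $W\le2\delta$ on $[t,t+d]$ for large $N$. Also \eqref{grad} holds on this interval.

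For $t\le t'\le t''\le t+d$ we have $W(t')\le2^{q-p}W(t'')$. Summing \eqref{grad}, we get
\begin{equation}\label{grad2}
u(t')-u(t'')\le C(t''-t'+1)\,W(t'')^{1/(p-1)}u(t'').
\end{equation}
We fix $\delta$ so small that \eqref{grad2} forces $d'\ge L+1$ and $d-d'\ge1$.

We claim that, for large $N$,
\begin{equation}\label{ratio}
\frac{\min\{d,N\}}{d-d'}\le\min\{1+d',\eta N\}.
\end{equation}
The first bound holds because $d-d'\ge1$. The second is clear if $d-d'\ge1/\eta$. If $d-d'<1/\eta$, then \eqref{grad2} gives $W(t+d)\ge c_\eta$. Hence $W\ge e^{-\theta}c_\eta$ on the interval of length $\min\{d,N\}$ ending at $t+d$. On that interval $u$ drops by a factor of at most $2$, so \eqref{steep} gives $\min\{d,N\}\le C_\eta\le\eta N$.

\smallskip
\noindent{\bf Step 3}. \emph{The region $t<t_1$.}
Let $\Gamma(z)=(1-u(t+z)/u(t))^{p-1}k(z)$. The first factor is non-decreasing in $z$, so Lemma \ref{Lk} gives
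\[
\int_4^L\Gamma\le CL^{1+\theta/2}\int_L^{L+1}\Gamma,\qquad
\int_d^\infty\Gamma\le C\,\frac{\min\{d,N\}}{d-d'}\int_{d'}^d\Gamma .
\]
We have $m=Wv^p/S$, and $v(t)^p\Gamma(z)\le2K(t,z)$ for $z\le d$. Therefore \eqref{H2} and \eqref{ratio} yield
\[
m(t)\le C\int_L^d\min\{z^{1+\theta},\eta N\}\,K(t,z)\,dz .
\]
On the other hand, \eqref{grad2} gives $K(t,z)\le Cz^{p-1}e^{-z/2}m(t+z)$ for $L\le z\le d$. Since $|\psi(t)|^2\le4\Delta_\psi(t,z)+2|\psi(t+z)|^2$, we conclude that
\[
\int_{-\infty}^{t_1}m|\psi|^2\,dt\le C\eta NQ(\psi)+C\|\psi\|^2\int_L^\infty z^{p+\theta}e^{-z/2}\,dz\le C\eta X .
\]
Together with Step 1, this proves \eqref{tail}.
\end{proof}

\subsection{The gap}
Constant factors, dilations and translations are accounted for by the moments
\[
\Pi(\psi)=\Big(\int_{\{t<0\}}\psi\,d\mu\Big)^2+\Big(\int_{\{t>0\}}\psi\,d\mu\Big)^2+N\Big|\int\psi\,\omega\,d\mu\Big|^2 .
\]

\begin{theorem}\label{Tgap}
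For every $\eta>0$ there is $R$ such that, for large $N$, every normalized extremal and every bounded measurable $\psi$ satisfy
\[
(2-\eta)\|\psi\|^2\le\frac{Q_R(\psi)+\eta\,Q(\psi)}{\tau H}+C\,\Pi(\psi).
\]
\end{theorem}

\begin{proof}
We may assume $X<\infty$. Choose $R\ge1$ as in \eqref{tight} and Lemma \ref{Ltail}. Let $\|\cdot\|_J$ be the norm of $L^2(\mu)$ restricted to $t\in J=[-R/\ve,R/\ve]$.

The first non-zero Neumann eigenvalue $\lambda$ of $-\partial_y^2+y\partial_y$ is at least $1$ on $[-R,R]$ and at least $2$ on $[0,R]$. Indeed, the derivative of the eigenfunction is a Dirichlet eigenfunction with eigenvalue $\lambda-1$, while $1$ and $y$ are positive solutions with eigenvalues $0$ and $1$. By Theorem \ref{T1}, the spectral gap of $m\,dt$ is therefore at least $(1-o(1))\ve^2$ on $J$, and at least $(2-o(1))\ve^2$ on each half of $J$.

Fix $z\in[1/R,R]$, and let $\bar\psi_j(t)=z^{-1}\int_0^z\psi_j(t+h)\,dh$. Then
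\[
z\,\partial_t\bar\psi_j=\psi_j(\cdot+z)-\psi_j,
\]
and $\|\bar\psi_j-\psi_j\|_J^2=o(X)$ by \eqref{shift}. By \eqref{tail}, the squared means of $\psi_0$ over the halves of $J$, and the squared norm of the mean of $\psi_1$ over $J$, are at most $C(\Pi(\psi)+\eta X)$. Apply the two Poincar\'e inequalities to $\bar\psi_0$ and $\bar\psi_1$. This gives
\[
\sum_{j=0,1}\|\psi_j(\cdot+z)-\psi_j\|_J^2\ge\ve^2z^2\big(2\|\psi_0\|_J^2+\|\psi_1\|_J^2-C\Pi(\psi)-C\eta X\big).
\]

By Lemma \ref{Lk}, $\lambda_1(z)\ge\lambda_2(z)=1-o(1)$. By the same lemma and \eqref{shift}, the terms with the factor $1-\lambda_j$ in \eqref{harm} contribute to $\int_Jm\Delta_\psi\,dt$ at least
\[
(1-\lambda_2(z))\Big(\|\psi_1\|_J^2+2\sum_{j\ge2}\|\psi_j\|_J^2-o(X)\Big).
\]
Add the two contributions and integrate against $\nu$. By \eqref{tight} and \eqref{tail},
\[
Q_R(\psi)\ge\tau H\big(2\|\psi\|^2-C\Pi(\psi)-C\eta X\big).
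\]
Since $N\asymp1/(\tau H)$, the theorem follows after renaming $\eta$.
\end{proof}

\section{A uniqueness theorem}\label{suniq}

\noindent{\it Ideas of the proof.}
Averaging the $p$-th powers of two extremals lowers both the energy and the $L^q$ norm. By Theorem \ref{Tgap}, the first effect is the larger one unless the extremals coincide.

\begin{proof}[Proof of Theorem \ref{T2}]
Let $u_1,u_2$ be normalized extremals, with associated functions $v_i$ and $m_i$. Put
\[
w=\Big(\frac{u_1^p+u_2^p}2\Big)^{1/p},\qquad\psi=\frac{u_1^p-u_2^p}{u_1^p+u_2^p},\qquad\bar m=w^qe^t .
\]
Then $m_{1,2}=\bar m(1\pm\psi)^\kappa$ and $\bar m\le(m_1+m_2)/2$. Label the extremals so that $n^2\coloneqq\int m_1\psi^2\ge\int m_2\psi^2$. We use the notation of Section \ref{sgap} for $u=u_1$.

Since $|\psi|\le1$, Theorem \ref{T1} gives $n\to0$. Moreover, $m_1-m_2=2\kappa m_1\psi+O(\bar m\psi^2)$ has integral zero over each of the half-lines $\pm t>0$. Hence
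\begin{equation}\label{Pi}
\Pi(\psi)\le Cn^4=o(n^2).
\end{equation}
We estimate $G=\frac12\big(\E(u_1)+\E(u_2)\big)-\E(w)$ from both sides.

\smallskip
\noindent{\bf Step 1}. \emph{$G\ge c\,Q(\psi)$.}
Give $\R^2$ the norm $|a|_*=(\frac12|a_1|^p+\frac12|a_2|^p)^{1/p}$. Let $a=(u_1,u_2)(t)$ and $b=(u_1,u_2)(t+z)$. The integrand of $G$ is $e^{(1-\tau)t}k(z)$ times
\[
|a-b|_*^p-(|a|_*-|b|_*)^p\ge|a-b|_*^{p-1}\big(|a-b|_*-|a|_*+|b|_*\big).
\]
Let $\ell$ be the linear functional of norm one with $\ell(a)=|a|_*$. The last factor is at least
\[
|b|_*-\ell(b)=|b|_*\Big(1-\frac12\sum_\pm\big(1\pm\psi(t)\big)^{1-1/p}\big(1\pm\psi(t+z)\big)^{1/p}\Big).
\]
By \eqref{young}, this is at least $c|b|_*(\psi(t+z)-\psi(t))^2$. So the integrand is at least $cK\Delta_\psi$. In particular $w\in D^{s,p}$.

\smallskip
\noindent{\bf Step 2}. \emph{$G\ge(\frac12-o(1))Q_R(\psi)$ for each fixed $R$.}
Put
\[
x_i=\frac{v_i(t+z)^p}{v_i(t)^p},\qquad\alpha_{1,2}=\frac{1\pm\psi(t)}2,\qquad\bar x=\alpha_1x_1+\alpha_2x_2,
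\]
and let $\Phi(x)=|1-rx^{1/p}|^p$. The integrand of $G$ equals
\[
\bar m(t)^{1-\tau}\big(\alpha_1\Phi(x_1)+\alpha_2\Phi(x_2)-\Phi(\bar x)\big)k(z).
\]
For $|t|\le R/\ve$ and $z\in[1/R,R]$, Theorem \ref{T1} gives $x_i\to1$, $\alpha_i\to\frac12$ and $\bar m/m_1\to1$. Also
\[
\psi(t+z)-\psi(t)=\frac{2\alpha_1\alpha_2(x_1-x_2)}{\bar x},\qquad\Phi''(1)=\tfrac{p-1}p\,r(1-r)^{p-2}.
\]
By Taylor's formula, the integrand is at least $(\frac12-o(1))\,m_1\Phi''(1)\Delta_\psi\,k$ in this range. It is non-negative elsewhere, so the claim follows.

\smallskip
\noindent{\bf Step 3}. \emph{Conclusion.}
For $1<\kappa<2$, the Taylor coefficients of $(1+y)^\kappa+(1-y)^\kappa$ are non-negative. Hence
\[
\tfrac12\big((1+\psi)^\kappa+(1-\psi)^\kappa\big)-1\le(2^{\kappa-1}-1)\psi^2 .
\]
Since $\E(u_i)=S$, $\E(w)\ge S\|w\|_q^p$ and $\|w\|_q\le1$,
\[
G\le S\big(1-\|w\|_q^q\big)\le S(2^{\kappa-1}-1)\int\bar m\psi^2\le(\log2+o(1))\,\tau H\,n^2 .
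\]
Theorem \ref{Tgap}, Steps 1 and 2, and \eqref{Pi} now give
\[
(2-\eta)\,n^2\le\big(2\log2+C\eta+o(1)\big)\,n^2 .
\]
As $\log2<1$, we can fix $\eta$ small and conclude that $n=0$ for large $N$. Thus $u_1=u_2$.
\end{proof}

\section{A stability theorem}\label{sstab}

\begin{proof}[Proof of Theorem \ref{T3}]
Fix a small $\eta=\eta(s,p)$, let $R$ be given by Theorem \ref{Tgap}, and fix a large $N$. Let $U$ be the normalized extremal. Constants $c',C'$ may now depend on $N$ and on the number $\delta$ chosen below.

\smallskip
\noindent{\bf Step 1}. \emph{Reduction to a neighborhood of $U$.}
Suppose that \eqref{stab} fails. By density there are $f_n\in C_c^\infty(\R^N)$ with $\|f_n\|_q=1$ and
\begin{equation}\label{contra}
\frac{\E(f_n)-S}{\inf_{V\in\mathcal M}\E(f_n-V)}\to0 .
\end{equation}
Since $0\in\mathcal M$, we have $\E(f_n)\to S$. By (F2) and Theorem \ref{T2}, we may assume that $f_n\to U$ in $D^{s,p}$.

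Translate $f_n$ so that the origin minimizes the strictly convex function
\[
a\mapsto\int(|x-a|-|x|)|f_n|^q\,dx .
\]
Then dilate it so that $\{t<0\}$ carries half of $|f_n|^q$. These maps tend to the identity, because $|f_n|^q\to U^q$ in $L^1$ and $U$ is radial and positive. So we still have $f_n\to U$. Dropping the index and writing $f=U(1+\varphi)$, we now have
\begin{equation}\label{orth}
\int\big(|1+\varphi|^q-1\big)\zeta\,d\mu=0\qquad\text{for }\zeta\in\{1_{\{t<0\}},1_{\{t>0\}},\omega_1,\dots,\omega_N\}.
\end{equation}

Let $\psi$ be the truncation of $\varphi$ to $[-\delta,\delta]$, where $\delta\in(0,\frac12)$ is small and independent of $n$. Put
\[
Y=\int|\varphi|^qd\mu=\|f-U\|_q^q,\qquad E=\|\psi\|^2+Y .
\]
Then $E\to0$. Pointwise,
\[
\big||1+\varphi|^q-1-q\psi\big|+|\varphi-\psi|\le C'(\psi^2+|\varphi|^q).
\]
So \eqref{orth} gives
\begin{equation}\label{orth2}
\Pi(\psi)\le C'E^2,\qquad\Big|\int\varphi\,d\mu\Big|\le C'E .
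\end{equation}

\noindent{\bf Step 2}. \emph{The local estimate.}
Test the equation of $U$ with $|f|^p/U^{p-1}$. With $\tilde r=u(t+z)/u(t)$, this gives
\begin{equation}\label{picone}
\E(f)=S\int|1+\varphi|^pd\mu+\mathcal R,
\end{equation}
where
\[
\mathcal R=\int_0^\infty\!\!\int_\R\int P_{\tilde r}\big(1+\varphi(t,\omega),1+\varphi(t+z,\omega')\big)\,d\pi_z\;v(t)^p\,dt\;k\,dz .
\]
Lemma \ref{LP}(b),(c) gives $\mathcal R\ge c\,Q(\psi)$. Lemma \ref{LP}(a),(c) and \eqref{core} give $\mathcal R\ge(1-\eta)\frac{p^2}2Q_R(\psi)$, when $N$ is large and $\delta$ is small. By Theorem \ref{Tgap} and \eqref{orth2},
\[
\mathcal R\ge(1-C\eta)\,p^2\tau H\|\psi\|^2-C'E^2 .
\]

The function $A\mapsto(1-\tau)|A|^q+\tau-|A|^p$ vanishes at $A=1$ together with its derivative, and its second derivative there is $pq\tau$. Recall that $\int|1+\varphi|^qd\mu=1$ and that $Sq/(Hp)$ is close to $1$. Hence, for small $\delta$,
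\[
S\Big(1-\int|1+\varphi|^pd\mu\Big)\le(1+\eta)\frac{p^2}2\tau H\|\psi\|^2+C'Y .
\]
Subtracting, we get $\E(f)-S\ge c'\|\psi\|^2-C'Y-C'E^2$. Since $E\to0$, it follows that $E\le C'(\E(f)-S+Y)$ for large $n$.

Next we use the inequality $|a+b|^p\ge|a|^p+p\Psi_p(a)b+c|b|^p$. Together with \eqref{orth2}, it gives
\[
c\,\E(f-U)\le\E(f)-S-pS\int\varphi\,d\mu\le C'(\E(f)-S+Y).
\]
By \eqref{sob}, $Y\le C'\E(f-U)^{\kappa}$, and this term can be absorbed because $\kappa>1$. Therefore $\E(f-U)\le C'(\E(f)-S)$ for large $n$. This contradicts \eqref{contra} and proves \eqref{stab}.

\smallskip
\noindent{\bf Step 3}. \emph{The exponent is optimal.}
Take a non-zero $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le U$. Let $f=U+\lambda\chi(\cdot-x_0)$ with $0<\lambda<1$. Then $\|f\|_q\ge1$, and $[f]^p\to[U]^p+\lambda^p[\chi]^p$ as $|x_0|\to\infty$. So the left side of \eqref{stab} is at most $C'\lambda^p$ for distant $x_0$.

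If $V\in\mathcal M$, the superlevel sets of $|V|$ are convex. Hence
\[
\min\{|V(x)|,|V(x+x_0)|\}\le|V(x+x_0/2)|.
\]
Since $\min\{f(x),f(x+x_0)\}\ge\lambda\chi(x)$, we obtain
\[
\lambda\|\chi\|_q\le\|f(\cdot+x_0/2)\|_{L^q(B_1)}+3\|f-V\|_q .
\]
The first term on the right tends to zero as $|x_0|\to\infty$. Thus $\inf_{V\in\mathcal M}[f-V]\ge c'\lambda$ for distant $x_0$. Letting $\lambda\to0$ excludes every exponent smaller than $p$.
\end{proof}

\end{document}
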